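\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\vv}{\mathsf{v}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Disorder-driven critical dynamics in the Kuramoto model without noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We study the original, deterministic Kuramoto model with $N$ rotators and i.i.d.\ frequencies at the onset of synchronization. It has been predicted that the critical window has width $N^{-2/5}$ and that, inside it, the order parameter has size $N^{-1/5}$ and evolves on the time scale $N^{2/5}$. We prove this dynamic scaling law and identify the limit. The rescaled order parameter solves an ordinary differential equation whose drift is a cubic polynomial plus a frozen Gaussian function. It comes down from infinity and settles at a positive, sample-dependent value. The result holds for Lorentzian frequencies from the fully synchronized state. It also holds for a class of analytic densities, including the Gaussian, when that state is first exposed to a weak external field.
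\end{abstract}

\tableofcontents

\section{Introduction}

Rotators with mean field coupling are the standard setting for the mathematical study of synchronization. In the model proposed by Kuramoto \cite{Kur75}, each of $N$ phases turns at its own frequency and is attracted, with strength $K$, by all the others. The frequencies are drawn once and for all from a density $g$, and the evolution is then deterministic. Synchrony is measured by the \emph{order parameter} $r_N$, the modulus of the barycenter of the rotators.

On bounded time intervals, the limit $N\to\infty$ is described by a kinetic equation \cite{Lan05}. For even, unimodal and sufficiently regular $g$, its behavior near the incoherent state depends on the position of $K$ relative to $K_c=2/(\pi g(0))$.
\begin{itemize}
\item \emph{Subcritical regime.} For $K<K_c$ the order parameter decays by Landau damping \cite{Die16,FGG16}.
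\item \emph{Supercritical regime.} A stable branch of partially locked states bifurcates at $K_c$, with order parameter of size $\sqrt{K-K_c}$ \cite{Chi15,Die16,DFG18}.
\item \emph{Critical regime.} At $K=K_c$ one complex mode is neutral. Its amplitude obeys an equation with cubic leading term \cite{Chi15,Die16}, and so decays like $t^{-1/2}$.
\end{itemize}
These results concern infinitely many rotators. The behavior of a large \emph{finite} population near $K_c$ is an old question. It was investigated by Daido \cite{Dai90} and is among the open problems discussed in Strogatz's survey \cite{Str00}.

Hong, Chat\'e, Park and Tang \cite{HCPT07} (see also \cite{HCTP15}) observed that sampling the frequencies adds an error of size $\sqrt{r/N}$ to Kuramoto's self-consistency equation. Balancing it against $(K-K_c)r$ and $r^3$, they predicted a window $|K-K_c|\sim N^{-2/5}$ in which $r_N\sim N^{-1/5}$. The corresponding dynamic scaling law, with time scale $N^{2/5}$, was studied by Choi, Ha and Kahng \cite{CHK13}. These predictions rest on heuristics and simulations, and we know of no proof.

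The available rigorous methods do not reach this regime. Gronwall's lemma links the finite system to the kinetic equation only up to times of order $\log N$. Polynomial times have been reached for Hamiltonian mean field systems near stable equilibria \cite{CaRo07}. At a critical point, the limit theorems we know of concern dynamics with thermal noise \cite{CoDP12,CoEi88,Daw83}, where the noise damps the non-critical modes.

\medskip
The subject of this paper is a proof of the dynamic scaling law for the model without noise. The guiding idea is due to Collet and Dai Pra \cite{CoDP12}: the sample fluctuation of the disorder, projected on the critical direction, acts as a frozen random drift, and this drift can override the dynamical fluctuations. They found that it does so in the random field Curie--Weiss model. For noisy rotators with two frequencies it does not, and the homogeneous scales $N^{-1/4}$ and $N^{1/2}$ survive. We show that rotators become disorder-dominated once the noise is removed. Our proof adapts their scheme as follows.
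\begin{itemize}
\item We locate the critical direction and show that the order parameter collapses on it. The system is then a scalar equation forced by the sampling error.
\item We bound the sampling error. There is no martingale to work with, and the mean field depends on the whole sample. We therefore prove an estimate that holds simultaneously for \emph{all} slowly varying fields. It rests on a sum rule, which controls the total variation of the phase as a function of the frequency.
\item We add a small corrector to the squared amplitude, in the spirit of \cite{CoDP12,PSV77}, to remove the oscillating part of the forcing. The work done by the mean field on a rotator is the real part of an analytic function of its frequency. At complex frequencies the rotator is damped, and collapses on an instantaneous equilibrium.
\item We identify the remaining drift and pass to the limit.
\end{itemize}
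Several tools are borrowed. The Riccati form of the equations and their continuation to complex frequencies come from \cite{MMS09,OtAn08}. The sum rules are trace formulas for Krein systems \cite{Den06}; the second is a continuous analogue of the higher order Szeg\H{o} theorem in \cite[Section 2.8]{Sim05}. The conjugacy between work and phase is a finite time form of the relation between Lyapunov exponent and rotation number \cite{JoMo82,Tho72}. We prove the versions that we need.

\section{The Kuramoto Model without Noise}

\subsection{Description of the Model}

Let $\omega_1,\dots,\omega_N$ be i.i.d.\ with law $\mu(d\omega)=g(\omega)d\omega$, and let $\mu_N$ be their empirical measure. We make the following assumption, which covers the Lorentzian and Gaussian densities.
\begin{itemize}
\item[{\bf (H1)}] The density $g$ is even, $g(\omega)<g(0)$ for $\omega\ne0$, and $g''(0)<0$. For some $d>0$, it extends analytically to a neighborhood of the strip $|\Im\zeta|\le d$, and $|g(\zeta)|\le C/(1+|\zeta|^2)$ in the strip.
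\end{itemize}
Fix $a\in\R$ and put
\[
K_c=\frac{2}{\pi g(0)},\qquad K_N=K_c+aN^{-2/5},\qquad k=\frac{K_N}{2},\qquad k_c=\frac{K_c}{2}.
\]
The Kuramoto equations and the order parameter are
\begin{equation}\label{kur}
\dot\theta_j=\omega_j+\frac{K_N}{N}\sum_{l=1}^N\sin(\theta_l-\theta_j),\qquad
z_N=\frac1N\sum_{j=1}^Ne^{i\theta_j},\qquad r_N=|z_N|.
\end{equation}
We start from the synchronized state $\theta_1(0)=\dots=\theta_N(0)=0$. We also allow a \emph{preparation time} $L\ge0$, independent of $N$. For $t<L$ the rotators are uncoupled and feel a constant field, $\dot\theta_j=\omega_j-2L^{-1/2}\sin\theta_j$. For $t\ge L$ they follow \eqref{kur}. The choice $L=0$ means that there is no preparation.

It is convenient to regard each rotator as driven by a complex field $F$. Let $\theta(t,\omega)$ solve
\begin{equation}\label{driven}
\partial_t\theta=\omega+2\Im\big(F(t)e^{-i\theta}\big),\qquad\theta(0,\omega)=0.
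\end{equation}
Then $\theta_j(t)=\theta(t,\omega_j)$ for the field $F=F_N$, where $F_N(t)=L^{-1/2}$ for $t<L$ and $F_N(t)=kz_N(t)$ for $t\ge L$.

\subsection{Limiting Dynamics}

The infinite critical system is \eqref{driven} with the field $F_\infty$ equal to $L^{-1/2}$ for $t<L$ and to $k_cz_\infty(t)$ for $t\ge L$, where
\[
z_\infty(t)=\int e^{i\theta(t,\omega)}\mu(d\omega).
\]
The phases driven by two bounded fields satisfy, uniformly in $\omega$,
\begin{equation}\label{gronwall}
|\theta(t,\omega)-\tilde\theta(t,\omega)|\le C_t\int_0^t|F-\tilde F|.
\end{equation}
Hence $z_\infty$ exists and is unique. Our second assumption concerns the infinite system only. It says that the initial state relaxes along the critical direction.
\begin{itemize}
\item[{\bf (H2)}] $0<\liminf_{t\to\infty}t|z_\infty(t)|^2\le\limsup_{t\to\infty}t|z_\infty(t)|^2<\infty$.
\end{itemize}

\begin{lemma}\label{lemH2}
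Assumption {\bf (H2)} holds in each of the following cases:
\begin{enumerate}
\item $g(\omega)=1/(\pi(1+\omega^2))$ and $L=0$;
\item $g$ is any density satisfying {\bf (H1)}, and $L$ exceeds a constant depending on $g$.
\end{enumerate}
\end{lemma}

\subsection{Dynamics of Critical Fluctuations}

The relevant part of the disorder consists of the frequencies of size $N^{-1/5}$. For $x\ge0$ and $\tau>0$ define
\[
W_N(x)=N^{3/5}(\mu_N-\mu)\big([-xN^{-1/5},xN^{-1/5}]\big),\qquad
R_N(\tau)=N^{1/5}r_N(N^{2/5}\tau).
\]
Let $W$ be a Brownian motion with $EW(x)^2=2g(0)x$. Set
\begin{equation}\label{Xi}
\Xi(R)=\int_0^{K_cR}\sqrt{1-\Big(\frac{x}{K_cR}\Big)^2}\,dW(x)=\int_0^1W\big(K_cR\sqrt{1-\lambda^2}\big)\,d\lambda .
\end{equation}
This is a centered Gaussian function with variance $8R/(3\pi)$. Finally, let
\[
\alpha=k_c\int\frac{g(0)-g(\omega)}{\omega^2}\,d\omega,\qquad
\beta=\frac{\pi}{2}k_c^3|g''(0)|,\qquad
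b(R)=\frac{a}{K_c}R-\beta R^3+\Xi(R).
\]
Both $\alpha$ and $\beta$ are positive.

\begin{lemma}\label{lemODE}
Almost surely, $b$ has a largest zero $R_*\in(0,\infty)$, and the problem
\begin{equation}\label{limit}
\alpha\dot R=b(R),\qquad R(0+)=+\infty
\end{equation}
has a unique solution on $(0,\infty)$. This solution stays above $R_*$ and decreases to $R_*$ as $\tau\to\infty$. The law of $R_*$ has unbounded support.
\end{lemma}

\begin{theorem}\label{main}
Assume {\bf (H1)}--{\bf (H2)}, and let $R$ solve \eqref{limit}. Then $(W_N,R_N)$ converges in law to $(W,R)$, for uniform convergence on compact subsets of $[0,\infty)$ and $(0,\infty)$ respectively.
\end{theorem}

For the Lorentzian density, $K_c=2$ and $\alpha=\beta=1$. By Lemma \ref{lemH2}, we obtain the following special case.

\begin{theorem}\label{lorentz}
Let the frequencies be i.i.d.\ standard Cauchy variables and $K_N=2+aN^{-2/5}$. Start \eqref{kur} with all phases equal. Then $N^{1/5}r_N(N^{2/5}\tau)$ converges in law, locally uniformly in $\tau>0$, to the solution of
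\[
\dot R=\frac a2R-R^3+\Xi(R),\qquad R(0+)=+\infty .
\]
\end{theorem}

The equation $b(R)=0$ is the scaling form of the sample-dependent self-consistency equation of \cite{HCPT07}. The theorems show that the dynamics selects its largest root. This root is random, and it is positive at every point of the window, even for $a<0$.

\begin{remark}
Here $N\to\infty$ is taken before $\tau\to\infty$, and we make no claim about averages over infinite time at fixed $N$. We do not treat incoherent initial data. For the Gaussian density we have verified {\bf (H2)} for large $L$, but not for $L=0$.
\end{remark}

\section{Driven Rotators}\label{secdriven}

This section contains the deterministic tools. The field $F:[0,t_*]\to\C$ is bounded and piecewise continuous, and no self-consistency is assumed.

The function $w=e^{i\theta}$ solves, with $\zeta=\omega$ and $w(0)=1$, the equation
\begin{equation}\label{riccati}
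\dot w=i\zeta w+F-\bar Fw^2 .
\end{equation}
When $\Im\zeta=y\ge0$, every solution satisfies
\begin{equation}\label{modulus}
\frac12\frac{d}{dt}|w|^2=-y|w|^2+(1-|w|^2)\Re(\bar Fw).
\end{equation}
Thus the closed unit disc is invariant. The solution $w(t,\zeta)$ is continuous in the closed upper half-plane and analytic in its interior.

Let $p_{s,t}(\zeta)$ be the value at time $t$ of the solution of \eqref{riccati} that vanishes at time $s\le t$. Define
\[
H_{s,t}(\zeta)=\int_s^t\bar F(\sigma)w(\sigma,\zeta)\,d\sigma,\qquad
A_{s,t}(\zeta)=\int_s^t\bar F(\sigma)p_{s,\sigma}(\zeta)\,d\sigma .
\]
On the real line we write $\Lambda_{s,t}=\Re H_{s,t}$, $\ell_{s,t}=\Re A_{s,t}$ and $\psi_t(\omega)=\theta(t,\omega)-\omega t$. Primes denote derivatives in the frequency. By \eqref{driven},
\begin{equation}\label{psiH}
\psi_t-\psi_s=-2\Im H_{s,t}.
\end{equation}
Suppose that $F$ is piecewise $\mathcal C^1$. Substituting $w=(\dot w-F+\bar Fw^2)/(i\zeta)$ and integrating by parts gives $H_{s,t}=O(1/|\zeta|)$, and likewise $A_{s,t}=O(1/|\zeta|)$. Both functions are bounded, so they belong to the Hardy space $H^2$ of the upper half-plane.

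\begin{lemma}\label{lemid}
Let $0\le s\le t\le t_*$.
\begin{enumerate}
\item On the real line, omitting the indices $s,t$,
\[
|p|^2\le2\ell,\qquad|\Lambda|\le\ell+|p|,\qquad|\Im(H-A)|\le2|p|.
\]
\item On the real line,
\[
\psi_t'=\int_0^t\big(e^{-2\Lambda_{s,t}}-1\big)ds\ge-2\int_0^t|p_{s,t}|\,ds .
\]
\item With $v(\sigma)=p_{s,\sigma}(i)$, the following sum rules hold:
\begin{align}
\frac1\pi\int\ell_{s,t}\,d\omega&=\int_s^t|F|^2,\label{sum1}\\
\frac1\pi\int\frac{\omega^2}{1+\omega^2}\,\ell_{s,t}\,d\omega&=\int_s^t\Big(|F-v|^2+\frac{|v|^4}{1-|v|^2}\Big)-\frac12\log(1-|v(t)|^2).\label{sum2}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
For real $\zeta$, equation \eqref{riccati} gives
\[
\frac{d}{dt}\log(1-|p|^2)=-F\bar p-\bar Fp,\qquad\frac{d}{dt}\log(1-\bar pw)=-F\bar p-\bar Fw .
\]
Hence $1-|p|^2=e^{-2\ell}$ and
\[
H=A+\log(1+q),\qquad q=\bar p\,\frac{w-p}{1-\bar pw},\qquad|q|=|p|<1 .
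\]
In particular $|\Lambda|\le\ell+\log(1+|p|)$, and the first statement follows. We also obtain $e^{-2\Lambda}\ge(1-|p|)/(1+|p|)\ge1-2|p|$. Differentiating \eqref{driven} gives $\partial_t\theta'=1-2\Re(\bar Fw)\theta'$, which proves the second statement.

The function $\Re A$ is bounded and harmonic, so
\[
\Re A(iy)=\frac1\pi\int\frac{y}{y^2+\omega^2}\,\ell\,d\omega .
\]
As $y\to\infty$, we have $y\,p_{s,\sigma}(iy)\to F(\sigma)$ boundedly, for almost every $\sigma$. Multiplying by $y$ and using monotone convergence gives \eqref{sum1}. Subtracting the case $y=1$, we find that the left side of \eqref{sum2} equals
\[
\int_s^t\Re\big(\bar F(F-v)\big)=\int_s^t\Big(|F-v|^2+\Re\big(\bar v(F-v)\big)\Big).
\]
By \eqref{modulus}, $\frac12\frac{d}{dt}|v|^2=(1-|v|^2)\Re(\bar v(F-v))-|v|^4$. This yields \eqref{sum2}.
\end{proof}

We now specify the fields that will occur. Fix $T>0$ and put
\[
\eta=N^{-2/5-1/200},\qquad\delta(t)=\eta+(1+t)^{-3/2}.
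\]

\begin{definition}\label{slow}
A piecewise $\mathcal C^1$ field on $[0,t_*]$, with $t_*\le TN^{2/5}$, is \emph{slow} with constant $C_0$ if, for $0\le s\le t\le t_*$,
\[
|F(t)|\le C_0(1+t)^{-1/2},\qquad|F(t)-F(s)|\le C_0(1+t-s)\,\delta(s).
\]
\end{definition}

The notation $x\lesssim y$ means that $x\le C(\log N)^Cy$ for large $N$, with $C$ depending only on $g$, $T$ and $C_0$. For $\Omega>0$ we consider the \emph{shell} $J_\Omega=\{\Omega\le|\omega|<2\Omega\}$, and we set $\tilde\Omega=\max(\Omega,1/\Omega)$.

\begin{lemma}\label{lemest}
If $F$ is slow, then for $0\le s\le t\le t_*$ and all $\Omega>0$,
\begin{gather}
\int\ell_{s,t}\,d\omega\lesssim1,\qquad\int\frac{\omega^2}{1+\omega^2}\,\ell_{s,t}\,d\omega\lesssim\frac1{1+s},\label{estl}\\
\int_{J_\Omega}|p_{s,t}|\,d\omega\lesssim\frac{\tilde\Omega^{1/2}}{(1+s)^{1/2}},\qquad
\int_{-\Omega}^{\Omega}|p_{s,t}|\,d\omega\lesssim\frac{(1+\Omega)^{1/2}}{(1+s)^{1/3}},\label{estp}\\
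\int_{J_\Omega}|\psi_t'|\,d\omega\lesssim\tilde\Omega^{1/2}(1+t)^{1/2},\label{var1}\\
\int_{-\Omega}^\Omega|\psi_t'|\,d\omega\lesssim\min\big\{(1+t)^{1/2}+t\Omega,\ (1+\Omega)^{1/2}(1+t)^{2/3}\big\}.\label{var2}
\end{gather}
Moreover, for $\Im\zeta\ge0$,
\begin{equation}\label{estH}
|H_{s,t}(\zeta)|\lesssim\min\big\{(1+t)^{1/2},\ 1+1/|\zeta|\big\}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{estl} follows from \eqref{sum1}. By \eqref{modulus}, $|v|$ stays below a constant smaller than $1$, and
\[
|v(\sigma)|\le\int_s^\sigma e^{-(\sigma-u)}|F(u)|\,du\lesssim(1+\sigma)^{-1/2}.
\]
Duhamel's formula and slowness then give
\[
|F(\sigma)-v(\sigma)|\lesssim(1+\sigma)^{-1/2}e^{-(\sigma-s)}+\delta(\sigma).
\]
Insert these bounds in \eqref{sum2}. Since $t\eta^2\lesssim N^{-2/5}\lesssim(1+s)^{-1}$, we obtain the second bound in \eqref{estl}.

The first bound in \eqref{estp} follows from $|p|^2\le2\ell$ and the Cauchy--Schwarz inequality. For the second, use $|p|\le1$ on $|\omega|\le(1+s)^{-1/3}$, and sum the first bound over dyadic shells outside this interval.

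The variation of a function on an interval equals its increment plus twice its negative variation. So, by Lemma \ref{lemid}, every bounded interval $I$ satisfies
\[
\int_I|\psi_t'|\,d\omega\le2\sup|\psi_t|+4\int_0^t\int_I|p_{s,t}|\,d\omega\,ds .
\]
We have $|\psi_t|\le2\int_0^t|F|\lesssim(1+t)^{1/2}$. Thus \eqref{var1} and \eqref{var2} follow from \eqref{estp} and $|p|\le1$.

The first bound in \eqref{estH} is clear. For the second, extend $F$ by the constant $F(t_*)$ and put $\tilde F(\sigma)=\int_\sigma^{\sigma+1}F$. Both $F-\tilde F$ and the derivative of $\tilde F$ are $O(\delta)$, and $\int_0^{t_*}\delta\lesssim1$. Therefore
\[
|H_{s,t}|\lesssim1+\frac1{|\zeta|}\Big|\int_s^t\overline{\tilde F}\,(\dot w-F+\bar Fw^2)\Big|\lesssim1+\frac1{|\zeta|},
\]
after an integration by parts in the term containing $\dot w$.
\end{proof}

The last tool is the collapse of a rotator with complex frequency. Put
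\[
\gamma(\rho,\omega)=\sqrt{(\rho^2-\omega^2/4)_+}\,.
\]

\begin{lemma}\label{lemcollapse}
Let $\zeta=\omega+iy$ with $y>0$, and let $0\le h\le t\le t_*$. Write $f=F(t)$ and $\varrho=|\zeta|+2|f|$. Then, with a universal constant $C$,
\[
\big|\Re(\bar fw(t,\zeta))-\gamma(|f|,\omega)\big|\le C\sqrt{y\varrho}+C|f|\Big(\frac\varrho ye^{-yh}+\frac{\varrho^2}{y^3}\sup_{[t-h,t]}|F-f|\Big).
\]
\end{lemma}

\begin{proof}
We may assume $f\ne0$. The roots of $i\zeta p+f-\bar fp^2=0$ have a product of modulus one, and they satisfy
\[
y|p|^2=(1-|p|^2)\Re(\bar fp).
\]
Hence exactly one root $p$ lies in the open unit disc. For this root, $\Re(\bar fp)\ge0$ and $|f|(1-|p|)/|p|\ge y/2$.

Let $D(w)=i\zeta-\bar f(w+p)=-f/p-\bar fw$. On the closed disc we have $y/2\le|D(w)|\le\varrho$, and also $\Re D(p)\le-y$. The vector field with frozen coefficient $f$ equals $(w-p)D(w)$. Therefore $q=(w-p)/D(w)$ satisfies
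\[
\dot q=D(p)\,q+\frac{D(p)}{D(w)^2}\big((F-f)-(\bar F-\bar f)w^2\big),\qquad|q|\le\frac4y .
\]
Integrating over $[t-h,t]$ gives
\[
|w(t,\zeta)-p|\le\frac{4\varrho}{y}e^{-yh}+\frac{8\varrho^2}{y^3}\sup_{[t-h,t]}|F-f| .
\]
Finally, $\Re(\bar fp)=-y/2+\Re\sqrt{|f|^2-\zeta^2/4}$, with the principal square root. Since $u\mapsto\Re\sqrt u$ is $\frac12$-H\"older on $\C$, this differs from $\gamma(|f|,\omega)$ by at most $C\sqrt{y\varrho}$.
\end{proof}

\section{Proofs for the Kuramoto Model}

\subsection{Preliminaries}

\paragraph{Proof of Lemma \ref{lemODE}.}
By \eqref{Xi}, $\Xi$ is continuous and grows sublinearly, so $b(R)\sim-\beta R^3$ at infinity. The events $\{\Xi(1/n)>n^{-1/2}\}$ all have the same positive probability. By Blumenthal's zero-one law, infinitely many of them occur almost surely. Hence $b$ takes positive values, and $R_*\in(0,\infty)$. Also $P(R_*>R)\ge P(b(R)>0)>0$ for every $R>0$.

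As long as a solution of \eqref{limit} is above $R_*$, it is determined by
\[
\tau=\alpha\int_{R(\tau)}^\infty\frac{d\rho}{|b(\rho)|}.
\]
It remains to show that this integral diverges at $R_*$. Let $R$ range over a compact subset of $(0,\infty)$. At a point $x$, the kernels in \eqref{Xi} for $R$ and $R+h$ differ by at most $C\min\{h^{1/2},h|x-K_cR|^{-1/2}\}$. Thus, for small $h>0$,
\[
E|\Xi(R+h)-\Xi(R)|^2\le Ch^2\log(1/h).
\]
By Dudley's entropy bound \cite{Dud73}, $\Xi$ almost surely has modulus of continuity $O(h\log(1/h))$ on such compact sets. So $|b(R_*+h)|\le Ch\log(1/h)$, and the integral diverges. \qed

\medskip
We need only two properties of the sample.

\begin{lemma}\label{lemsample}
\begin{enumerate}
\item With probability tending to one, for every interval $I\subset\R$ and every $\xi\in[0,N]$,
\begin{equation}\label{good}
\Big|\int_Ie^{i\xi\omega}\,d(\mu_N-\mu)\Big|\le(\log N)^2\Big(\sqrt{\frac{\mu(I)}N}+\frac1N\Big).
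\end{equation}
\item $W_N\to W$ in law, locally uniformly, and the variables $\sup_x|W_N(x)|/(1+x)$ are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\R$ into $N$ intervals of $\mu$-mass $1/N$. Bernstein's inequality and a union bound give \eqref{good}, with $C\log N$ in place of $(\log N)^2$, for all unions of consecutive cells and all $\xi\in N^{-4}\mathbb Z\cap[0,N]$. In particular each cell has $\mu_N$-mass $O(\log N/N)$, which allows us to pass to arbitrary intervals. With probability tending to one, $\max_j|\omega_j|\le N^2$. Then $\int\min(1,N^{-4}|\omega|)\,d(\mu_N+\mu)\le C/N$, which allows us to pass to arbitrary $\xi$.

Let $G_N$ and $G$ be the distribution functions of $|\omega|$ under $\mu_N$ and $\mu$. The process $(G_N-G)/(1-G)$ is a martingale, and the martingale central limit theorem gives $W_N\to W$. We also have $E\sup_{u\le u_0}|G_N(u)-G(u)|^2\le CG(u_0)/N$. This follows from Doob's inequality if $G(u_0)\le\frac12$, and from the Dvoretzky--Kiefer--Wolfowitz inequality otherwise. Hence $E\sup_{x\le2^n}W_N(x)^2\le C2^n$, and summing over $n$ gives tightness.
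\end{proof}

By Skorokhod's representation theorem, applied along subsequences, it suffices to prove the following deterministic statement. \emph{Suppose that a sequence of samples satisfies \eqref{good}, that $|W_N(x)|\le M_0(1+x)$, and that $W_N$ converges locally uniformly to a path $W$ for which \eqref{limit} has a unique solution, as described in Lemma \ref{lemODE}. Then $R_N\to R$ locally uniformly.} We fix such a sequence from now on, and we write $\Delta[\varphi]=\int\varphi\,d(\mu_N-\mu)$.

\begin{lemma}\label{lemdisc}
Let $\varphi$ be continuous and of bounded variation on a bounded interval $I$. Put $\mm=\int_I|\varphi|\,d\mu$ and $\vv=\sup_I|\varphi|+\operatorname{Var}_I\varphi$. Then, for $\xi\in[0,N]$,
\[
\big|\Delta[\mathbf 1_Ie^{i\xi\omega}\varphi]\big|\lesssim\sqrt{\frac{\mm\vv}{N}}+\frac\vv N .
\]
\end{lemma}

\begin{proof}
We may assume $\varphi\ge0$. The set $\{\varphi>\lambda\}$ consists of $n(\lambda)$ intervals, and $\int_0^\infty n(\lambda)\,d\lambda\le\vv$. By \eqref{good} and the Cauchy--Schwarz inequality,
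\[
\big|\Delta[\mathbf 1_{\{\varphi>\lambda\}}e^{i\xi\omega}]\big|\lesssim\sqrt{n(\lambda)\,\mu(\varphi>\lambda)/N}+n(\lambda)/N .
\]
Integrate in $\lambda$ and apply Cauchy--Schwarz again.
\end{proof}

The function $\varphi$ in this lemma may depend on the sample in any way.

We also need the linearized dynamics. Let $\hat g(t)=\int e^{i\omega t}g(\omega)\,d\omega$, so that $|\hat g(t)|\le Ce^{-dt}$ for $t\ge0$. The symbol $*$ denotes convolution on $[0,\infty)$.

\begin{lemma}\label{lemres}
There are $c>0$ and a kernel $Q$ with $|Q(t)|\le Ce^{-ct}$ such that, for locally bounded $f$, the equation $f-k_c\hat g*f=S$ implies
\[
f(t)=\frac1\alpha\int_0^tS+S(t)+(Q*S)(t).
\]
\end{lemma}

\begin{proof}
The function $\Phi(\lambda)=k_c\int_0^\infty e^{-\lambda t}\hat g(t)\,dt$ is analytic for $\Re\lambda>-d$. In the half-plane $\Re\lambda\ge-d/2$ it vanishes at infinity and is square integrable on vertical lines.

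For $\Re\lambda\ge0$, its real part is the Poisson extension of $g/g(0)$. By {\bf (H1)}, the only zero of $1-\Phi$ in this half-plane is $\lambda=0$. For real $\lambda>0$,
\[
1-\Phi(\lambda)=k_c\int\frac{\lambda\,(g(0)-g(\omega))}{\lambda^2+\omega^2}\,d\omega ,
\]
so this zero is simple, with derivative $\alpha$. For small $c>0$ there is no other zero with $\Re\lambda\ge-c$.

The resolvent kernel has Laplace transform $\Phi+\Phi^2/(1-\Phi)$. Invert the second term and move the contour to $\Re\lambda=-c$. The residue at $0$ is $1/\alpha$, and the remainder is $O(e^{-ct})$.
\end{proof}

\subsection{Collapsing Terms}

For any field $F$ we define the \emph{sampling error}
\[
\eps(t)=\Delta[w(t,\cdot)].
\]
We first show that it is smaller than $\eta$ for every slow field.

\begin{proposition}\label{propeps}
If $F$ is slow, then $|\eps(t)|\lesssim N^{-2/5-1/120}$ for $t\le t_*$.
\end{proposition}

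\begin{proof}
Write $w(t,\omega)=e^{i\omega t}\varphi(\omega)$ with $\varphi=e^{i\psi_t}$. We apply Lemma \ref{lemdisc} with $\xi=t$.

\smallskip\noindent
\emph{Step 1: small and large frequencies.} The sets $\{|\omega|\le N^{-1/2}\}$ and $\{|\omega|\ge N^{1/2}\}$ have mass $\lesssim N^{-1/2}$ under both $\mu$ and $\mu_N$. On a shell $J_\Omega$ between them we have $\mm\lesssim1/\tilde\Omega$, and $\vv\lesssim\tilde\Omega^{1/2}(1+t)^{1/2}$ by \eqref{var1}. The shell therefore contributes
\[
\lesssim N^{-1/2}(1+t)^{1/4}\,\tilde\Omega^{-1/4}+N^{-1/2}.
\]
Put $P=N^{1/30}$ and $s=P^3$, so that the desired bound is $N^{-2/5}P^{-1/4}$. If $t\le s$, summing over dyadic shells concludes the proof. If $t>s$, the same sum takes care of all frequencies outside $J=\{1/P\le|\omega|\le P\}$.

\smallskip\noindent
\emph{Step 2: intermediate frequencies.} Write $\ell_{s,t}=\ell_1+\ell_2$, where $\ell_1$ is the restriction to $|\omega|\le1/(2P)$. By \eqref{estl},
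\[
\|\ell_1\|_{L^1}\lesssim1,\qquad\|\ell_2\|_{L^1}\lesssim P^2/s=1/P .
\]
Let $\mathcal H$ be the Hilbert transform, so that $\Im A_{s,t}=\mathcal H\ell_{s,t}$. Define $\varphi_0=\exp(i\psi_s-2i\mathcal H\ell_1)$.

On $J$ we have $|(\mathcal H\ell_1)'|\lesssim\omega^{-2}$. Together with \eqref{var1}, this bounds the variation of $\varphi_0$ on each half of $J$ by $\lesssim P^2$. So $e^{i\omega t}\varphi_0$ contributes $\lesssim PN^{-1/2}$, which is small enough.

By \eqref{psiH} and Lemma \ref{lemid},
\[
|\varphi-\varphi_0|\le4|p_{s,t}|+2\min(1,|\mathcal H\ell_2|).
\]
The bound \eqref{estp} and the decay of $g$ give $\int|p_{s,t}|\,d\mu\lesssim1/P$. The weak type inequality $|\{|\mathcal H\ell_2|>\lambda\}|\le C\|\ell_2\|_{L^1}/\lambda$, integrated over $\lambda\in[1/N,1]$, gives $\int\min(1,|\mathcal H\ell_2|)\,d\mu\lesssim1/P$. Thus $\varphi-\varphi_0$ has $\mm\lesssim1/P$ and $\vv\lesssim P^{1/2}N^{1/5}$ on each half of $J$. Its contribution is $\lesssim N^{-2/5}P^{-1/4}$.
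\end{proof}

Conversely, a small sampling error forces the actual mean field to collapse on the critical direction, and hence to be slow.

\begin{proposition}\label{propred}
Let $F=F_N$ and $t_*\le TN^{2/5}$. Suppose that $|F(t)|\le M(1+t)^{-1/2}$ and $|\eps(t)|\le\eta$ on $[0,t_*]$. Then there is a continuous, piecewise $\mathcal C^1$ function $U$ with
\begin{equation}\label{FU}
|F(t)-kU(t)|+|\dot U(t)|\le C\delta(t).
\end{equation}
In particular $F$ is slow. For $L<t\le t_*$,
\begin{equation}\label{amp}
\frac\alpha2\frac{d}{dt}|U|^2=\frac1k\Re(\bar F\eps)+\frac a{K_c}N^{-2/5}|U|^2-\beta|U|^4+O(\delta(t)^2).
\end{equation}
The constants depend only on $g,a,T,M$, and not on $L$. The bounds \eqref{FU} and \eqref{amp} also hold for $F_\infty$, with $\eps=\eta=a=0$ and no restriction on $t_*$.
\end{proposition}

\begin{proof}
On the line $\Im\zeta=d$, identity \eqref{modulus} gives $|w(t,\zeta)|\le C(1+t)^{-1/2}$. Duhamel's formula reads
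\begin{equation}\label{duh}
w(t,\zeta)=e^{i\zeta t}+\int_0^te^{i\zeta(t-\sigma)}(F-\bar Fw^2)(\sigma)\,d\sigma .
\end{equation}
Moving the frequency integral to this line, we obtain
\begin{equation}\label{mean}
\int w(t,\omega)\,\mu(d\omega)=\hat g(t)+(\hat g*F)(t)-\mathcal N(t),
\end{equation}
where
\[
\mathcal N(t)=\int_{\Im\zeta=d}g(\zeta)\int_0^te^{i\zeta(t-\sigma)}\bar F(\sigma)w(\sigma,\zeta)^2\,d\sigma\,d\zeta=O\big((1+t)^{-3/2}\big).
\]

Let $f=F/k$ and $S=f-k_c\hat g*f$. For $t<L$ the field is constant and $k_c\int_0^\infty\hat g=1$, so $S=O(e^{-dt})$. For $t\ge L$ we have $f=z_N$, and so
\begin{equation}\label{S}
S=\eps+\hat g+(k-k_c)\,\hat g*f-\mathcal N .
\end{equation}
Since $k-k_c=O((1+t)^{-1})$, in both cases $S=O(\delta)$. Define $U(t)=\alpha^{-1}\int_0^tS$. Lemma \ref{lemres} gives \eqref{FU}, and hence $|F(t)-F(s)|\le C(1+t-s)\delta(s)$ for $s\le t$.

We can now freeze $F$ in all the convolutions, because their kernels decay exponentially. This gives $\hat g*f=U/k_c+O(\delta)$. By \eqref{duh}, it also gives $w(t,\zeta)=iF(t)/\zeta+O(\delta(t))$, uniformly on $\Im\zeta=d$. Consequently
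\[
\mathcal N=|F|^2F\int_{\Im\zeta=d}g(\zeta)\Big(\frac i\zeta\Big)^3d\zeta+O\Big(\frac{\delta(t)}{1+t}\Big).
\]
Since $g(\zeta)/\zeta^3$ is odd, the residue theorem shows that the integral equals $-\pi g''(0)/2$. Thus \eqref{S} becomes
\[
\alpha\dot U=\eps+\frac a{K_c}N^{-2/5}U-\beta|U|^2U+O\Big(\frac{\delta(t)}{1+t}\Big).
\]
Multiply by $\bar U=O((1+t)^{-1/2})$, take real parts, and use \eqref{FU} in the first term. This proves \eqref{amp}.

The restriction on $t_*$ was used only to bound $k-k_c$, so the same proof applies to $F_\infty$.
\end{proof}

\subsection{Perturbation Theory}

On the critical scale, the polynomial terms of \eqref{amp} have size $N^{-4/5}$. Our bound on the forcing $\Re(\bar F\eps)$ is much larger. We now show that the forcing is a function of $|F|$ plus the derivative of a small corrector.

\begin{proposition}\label{propcorr}
If $F$ is slow, the function
\[
e(t)=\int_0^t\Big(\Re\big(\bar F(\sigma)\eps(\sigma)\big)-\Delta\big[\gamma(|F(\sigma)|,\cdot)\big]\Big)d\sigma
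\]
satisfies $\sup_{t\le t_*}|e(t)|=o(N^{-2/5})$, uniformly over slow fields with a given constant.
\end{proposition}

\begin{proof}
Define $\kappa$ by $\kappa^{66}=N^{1/200}$. We prove that $|e(t)|\lesssim N^{-2/5}\kappa^{-1/2}$.

By Proposition \ref{propeps} and Lemma \ref{lemdisc}, the integrand is $\lesssim|F|N^{-2/5-1/120}$. So the times $\sigma\le\kappa^{66}$ contribute $\lesssim\kappa^{33}N^{-2/5-1/120}$, which is small enough. By a dyadic decomposition of time, it remains to bound $e(t)-e(s)$ for $\kappa^{66}\le s\le t\le\min(2s,t_*)$.

Fix such $s$ and $t$. Write $H=H_{s,t}$, $\Lambda=\Lambda_{s,t}$ and $\psi=\psi_t-\psi_s$. Then
\[
e(t)-e(s)=\Delta[\Lambda-\Gamma],\qquad\Gamma(\omega)=\int_s^t\gamma(|F(\sigma)|,\omega)\,d\sigma .
\]
Put $\omega_0=\kappa s^{-1/2}\le1$. For large $N$, the function $\Gamma$ vanishes outside $[-\omega_0,\omega_0]$. Its supremum and its variation are $\lesssim\sqrt s$. By \eqref{estH}, the frequencies $|\omega|>\sqrt N$ contribute $\lesssim N^{-1/2}$, and we discard them.

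\smallskip\noindent
\emph{Step 1: variation above the real line.} For $\Omega\ge s^{-1/2}$, the bound \eqref{var2} reads
\[
\int_{-\Omega}^\Omega|\psi'|\lesssim V(\Omega):=\min\big\{s\Omega,\ s^{2/3}(1+\Omega)^{1/2}\big\}.
\]
Cauchy's formula, \eqref{psiH} and an integration by parts give, for $\Im\zeta>0$,
\begin{equation}\label{cauchy}
H'(\zeta)=-\frac1{2\pi}\int\frac{\psi'(\nu)}{\nu-\zeta}\,d\nu .
\end{equation}
The integral converges absolutely. Split it into $|\nu|\le2\Omega$ and dyadic shells. For $N^{-3}\le y\le1$ and $s^{-1/2}\le\Omega\le N$, we obtain
\begin{equation}\label{varH}
\int_{-\Omega}^\Omega|H'(\omega+iy)|\,d\omega\lesssim\sum_{n\ge1}2^{-n}V(2^n\Omega)\lesssim V(\Omega).
\end{equation}
Indeed, the second entry of the minimum is summable in $n$. To bound the sum by $s\Omega$, use the first entry for $n\le C\log N$ and the second for larger $n$.

\smallskip\noindent
\emph{Step 2: leaving the real line.} Let $y_0=N^{-3}$ and $\Lambda_0(\omega)=\Re H(\omega+iy_0)$. Integrating \eqref{cauchy} vertically gives
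\[
|\Lambda_0(\omega)-\Lambda(\omega)|\le\int|\psi'(\nu)|\,\chi(\nu-\omega)\,d\nu,\qquad\chi(x)=\log(1+y_0^2/x^2).
\]
For $|\omega|\le\sqrt N$, the range $|\nu|>2\sqrt N$ contributes $\lesssim y_0^2s^{2/3}$. Since $\int\chi=2\pi y_0$, it follows that
\begin{equation}\label{leave1}
\int_{|\omega|\le\sqrt N}|\Lambda_0-\Lambda|\,d\mu\lesssim N^{-2}.
\end{equation}

The measure $\mu_N$ needs more care, because $\psi'$ may have a high peak near a sample point. We split the pairs $(\nu,\omega)$ into three classes.
\begin{itemize}
\item Pairs with $|\nu-\omega|\le(1+|\psi'(\nu)|)^{-2}$ contribute at most $\int|x|^{-1/2}\chi(x)\,dx=C\sqrt{y_0}$.
\item For pairs with $|\nu-\omega|>1/N$, we have $\chi\le N^{-4}$.
\item For the other pairs, $\chi\le C+C\log(1+|\psi'(\nu)|)\lesssim\min\{\sqrt s,1+1/|\nu|\}$, by the second part of Lemma \ref{lemid} and \eqref{estH}. By \eqref{good}, the interval $|\omega-\nu|\le1/N$ has $\mu_N$-mass $\lesssim1/N$.
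\end{itemize}
As $s\lesssim N^{2/5}$, we conclude that
\begin{equation}\label{leave2}
\int_{|\omega|\le\sqrt N}|\Lambda_0-\Lambda|\,d\mu_N\lesssim\frac{\sqrt s\,V(1)+V(2\sqrt N)}N\lesssim N^{-29/60}.
\end{equation}

We may therefore replace $\Lambda$ by $\Lambda_0$. We apply Lemma \ref{lemdisc}, with $\xi=0$, to $\Lambda_0-\Gamma$ on $[-\omega_0,\omega_0]$ and on $O(\log N)$ dyadic shells, the last one truncated at $\sqrt N$. On a piece of scale $\Omega$, \eqref{varH} and \eqref{estH} give $\vv\lesssim V(\Omega)$, so $\vv/N\lesssim N^{-29/60}$. Since $(\sqrt s/N)^{1/2}\lesssim N^{-2/5}$, it now suffices to show that each piece satisfies
\begin{equation}\label{goal}
\mm\vv\lesssim\sqrt s/\kappa .
\end{equation}

\smallskip\noindent
\emph{Step 3: drifting rotators.} Consider a shell $J_\Omega$ with $\Omega\ge\omega_0$. Here $\Gamma=0$ and $|\Lambda|\le\ell_{s,t}+|p_{s,t}|$. We use \eqref{estl}, \eqref{estp} and \eqref{leave1}. If $\Omega\le1$, then $\mm\lesssim s^{-1}\Omega^{-2}+s^{-1/3}$, and so
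\[
\mm\vv\lesssim s^{-1}\Omega^{-2}\cdot s\Omega+s^{-1/3}\cdot s^{2/3}\le\omega_0^{-1}+s^{1/3}.
\]
If $\Omega\ge1$, the decay of $g$ gives $\mm\lesssim s^{-1/3}\Omega^{-3/2}$, and so $\mm\vv\lesssim s^{1/3}$. Both bounds imply \eqref{goal}, because $s^{1/6}\ge\kappa$.

\smallskip\noindent
\emph{Step 4: rotators in or near the locking region.} On $[-\omega_0,\omega_0]$ we have $\vv\lesssim s\omega_0=\kappa\sqrt s$. So we must prove that $\mm\lesssim\kappa^{-2}$. Let $y=\kappa^{-7}s^{-1/2}$. By \eqref{varH},
\[
\int_{-\omega_0}^{\omega_0}|\Re H(\omega+iy)-\Lambda_0(\omega)|\,d\omega\lesssim y\,s\,\omega_0=\kappa^{-6}.
\]
Apply Lemma \ref{lemcollapse} at each time $\sigma\in[s,t]$, with $h=(\log N)^2/y\le s/2$. We have $\varrho\lesssim\omega_0$ and $\delta(s/2)\lesssim\kappa^{-33}/s$. The oscillation of $F$ on $[\sigma-h,\sigma]$ is therefore $\lesssim\kappa^{-33}/(sy)$. The exponential term in the lemma is negligible, and we get, for $|\omega|\le\omega_0$,
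\[
|\Re H(\omega+iy)-\Gamma(\omega)|\lesssim s\sqrt{y\omega_0}+\sqrt s\,\frac{\omega_0^2\,\kappa^{-33}}{s\,y^4}\lesssim\sqrt s\,\kappa^{-3}.
\]
Integrating over $[-\omega_0,\omega_0]$ gives $\mm\lesssim\kappa^{-2}$, which completes the proof.
\end{proof}

\subsection{Identification of the Limiting Equation and Convergence}

The drift produced by Proposition \ref{propcorr} is a functional of $W_N$. Indeed,
\[
\gamma(\rho,\omega)=\rho\int_0^1\mathbf 1\big\{|\omega|\le2\rho\sqrt{1-\lambda^2}\big\}\,d\lambda .
\]
For $t\ge L$ we have $|F_N|=kr_N$, and hence
\begin{equation}\label{drift}
\frac1k\Delta[\gamma(|F_N|,\cdot)]=N^{-3/5}r_N\,\Xi_N(N^{1/5}r_N),\qquad
\Xi_N(R):=\int_0^1W_N\big(K_NR\sqrt{1-\lambda^2}\big)d\lambda .
\end{equation}
By our choice of samples, $\Xi_N\to\Xi$ locally uniformly and $|\Xi_N(R)|\le CM_0(1+R)$.

\paragraph{Proof of Theorem \ref{main}.}
Fix $T>0$ and take $F=F_N$. By {\bf (H2)}, we can take a constant $M>2\sup_t(1+t)^{1/2}|F_\infty(t)|$. It will be specified below, together with a time $t_0>\max(L,1)$; neither depends on $N$. Define
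\[
t_*=TN^{2/5}\wedge\inf\big\{t:\ |F(t)|\ge M(1+t)^{-1/2}\ \text{ or }\ |\eps(t)|\ge\eta\big\}.
\]

\smallskip\noindent
\emph{Step 1: bounded times.} On $[0,t_0+1]$ the field is bounded, so it is slow with a constant depending on $t_0$ and $L$. By Proposition \ref{propeps}, $\eps=o(\eta)$ there. By \eqref{gronwall} and Gronwall's lemma, $F_N\to F_\infty$ uniformly on this interval. Hence $t_*>t_0$ for large $N$.

\smallskip\noindent
\emph{Step 2: the corrected amplitude.} Propositions \ref{propred}, \ref{propeps} and \ref{propcorr} apply on $[0,t_*]$, with constants that do not depend on $t_0$. In particular $|\eps|\le\eta/2$ on this interval for large $N$. Put
\[
X=|U|^2-\frac2{\alpha k}\,e .
\]
By \eqref{amp} and \eqref{drift}, on $[t_0,t_*]$ we have
\begin{equation}\label{X}
\frac\alpha2\dot X=\frac a{K_c}N^{-2/5}|U|^2-\beta|U|^4+N^{-3/5}r_N\,\Xi_N(N^{1/5}r_N)+O(\eta^2+t^{-3}).
\end{equation}
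Let $Y(t)=tX(t)$. By Proposition \ref{propcorr} and \eqref{FU},
\begin{equation}\label{close}
t|U|^2=Y+o(1),\qquad t\,r_N^2=Y+O(1/t)+o(1).
\end{equation}
Here and below, $o(1)$ is uniform in $t\in[t_0,t_*]$ as $N\to\infty$.

Write $\tau=tN^{-2/5}\le T$. Multiply \eqref{X} by $t^2$, and use the bound on $\Xi_N$ together with $N^{-3/5}r_N\le N^{-2/5}r_N^2+N^{-4/5}$. This gives
\begin{equation}\label{Y}
\Big|t\dot Y-Y+\frac{2\beta}\alpha Y^2\Big|\le C_1\tau(1+|Y|)+\frac{C_2}t+o(1).
\end{equation}
The constant $C_1$ depends only on $g,a,T,M_0$. The constant $C_2$ depends also on $M$.

\smallskip\noindent
\emph{Step 3: removing the stopping time.} By {\bf (H2)}, we can choose $Y_-$ and $Y_+$ such that
\begin{gather*}
0<Y_-<\min\Big\{\frac\alpha{4\beta},\ \liminf_{t\to\infty}t|z_\infty|^2\Big\},\qquad Y_+>\limsup_{t\to\infty}t|z_\infty|^2,\\
\frac{2\beta}\alpha Y_+^2>Y_++C_1T(1+Y_+)+1 .
\end{gather*}
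Next choose $M$ so large that, in addition, $M^2>4k_c^2(Y_++1)$. Finally choose $t_0$ large.

By Step 1 and \eqref{close}, $Y_-<Y(t_0)<Y_+$ for large $N$. By \eqref{Y}, $\dot Y<0$ whenever $Y=Y_+$. Hence $Y\le Y_+$ on $[t_0,t_*]$, and on this interval
\[
(1+t)|F(t)|^2\le2k^2(Y_++1)<M^2 .
\]
Both $F$ and $\eps$ are continuous after time $L$, so $t_*=TN^{2/5}$.

Similarly, there is $\tau_0>0$, independent of $N$, such that $\dot Y>0$ whenever $Y=Y_-$ and $\tau\le\tau_0$. Thus $Y\ge Y_-$ on $[t_0,\tau_0N^{2/5}]$.

\smallskip\noindent
\emph{Step 4: conclusion.} Let $X_N(\tau)=N^{2/5}X(N^{2/5}\tau)$. On compact subsets of $(0,T]$, the estimates \eqref{close} and \eqref{X} give
\[
X_N=R_N^2+o(1),\qquad\frac\alpha2\frac{dX_N}{d\tau}=R_N\,b(R_N)+o(1).
\]
By Step 3, these functions are bounded and equicontinuous on such sets. Every limit point $X_\infty$ is nonnegative and solves
\[
\frac\alpha2\dot X_\infty=\sqrt{X_\infty}\;b\big(\sqrt{X_\infty}\big),\qquad X_\infty(\tau)\ge Y_-/\tau\quad\text{for }\tau\le\tau_0 .
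\]
So $\sqrt{X_\infty}$ solves \eqref{limit} for as long as it is positive. By Lemma \ref{lemODE}, it coincides with $R$ and stays above $R_*>0$. The limit point is therefore unique, and $R_N\to R$ uniformly on compact subsets of $(0,T]$. Since $T$ is arbitrary, the theorem follows. \qed

\paragraph{Proof of Lemma \ref{lemH2}.}
For the Lorentzian density, Poisson's formula gives $z_\infty(t)=w(t,i)$, as in \cite{OtAn08}. With $L=0$ and $k_c=1$, equation \eqref{riccati} becomes $\dot z_\infty=-|z_\infty|^2z_\infty$. Hence $z_\infty(t)=(1+2t)^{-1/2}$.

For general $g$, take $F=F_\infty$ and $L\ge1$. Choose $0<Y_-<Y_+$ such that $(Y_-,Y_+)$ contains both $k_c^{-2}$ and $\alpha/(2\beta)$. Then choose $M>2$ with $M^2>4k_c^2(Y_++1)$. Let $t_*$ be the first time at which $|F(t)|\ge M(1+t)^{-1/2}$.

By \eqref{mean}, $F(L)=L^{-1/2}+O(L^{-3/2})$, so $t_*>L$ for large $L$. By Proposition \ref{propred}, the function $Y=t|U|^2$ satisfies, on $[L,t_*)$,
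\[
Y(L)=k_c^{-2}+O(1/L),\qquad t\dot Y=Y-\frac{2\beta}\alpha Y^2+O(1/t),\qquad t|z_\infty|^2=Y+O(1/t).
\]
The constants do not depend on $L$. For large $L$, therefore, $Y$ cannot leave $[Y_-,Y_+]$. The choice of $M$ then forces $t_*=\infty$, and {\bf (H2)} follows. \qed

\end{document}
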